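# Selberg's correspondence in variable negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed hyperbolic surface, the high zeros of the Selberg zeta function are given by $k_j^2=\lambda_j-\frac14$, where the $\lambda_j$ are the Laplace eigenvalues. We prove a version of this correspondence on every closed manifold of negative curvature, in any dimension and without pinching. The high zeros of the Gutzwiller–Voros zeta function satisfy $k_j^2=\mu_j+O(\mu_j^{-\varepsilon})$, where the $\mu_j$ are the eigenvalues of an explicit bounded self-adjoint perturbation of the Laplacian. It follows that $k_j^2=\lambda_j+O(1)$, and that $k_j^2=\lambda_j-\bar q+o(1)$ for almost all $j$, with a geometric constant $\bar q>0$. On surfaces, the zeros and the eigenvalues therefore have the same level spacing statistics.

## 1. Introduction

Let $N$ be a closed connected smooth Riemannian manifold of dimension $d+1\ge2$, with negative sectional curvature. Let $\tilde N$ be its universal cover, $\Gamma$ the deck group, and $G_t$ the geodesic flow. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the Laplacian $\Delta\ge0$. The Gutzwiller–Voros zeta function is
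$$Z(s)=\exp\Big(-\sum_\gamma\sum_{m\ge1}\frac{e^{-sm\ell_\gamma}}{m\,|\det(1-\mathcal P_\gamma^m)|^{1/2}}\Big).$$
Here $\gamma$ runs over the primitive closed orbits of $G_t$, with length $\ell_\gamma$ and linearized Poincaré map $\mathcal P_\gamma$. We write $s=-ik$.

### Previous results

On a hyperbolic surface, $Z(s)$ is the Selberg zeta function at $s+\frac12$, and its high zeros are given by $k^2=\lambda_j-\frac14$ [Se]. Behind this lies an exact correspondence between Pollicott–Ruelle resonant states and Laplace eigenfunctions [DFG, GHW]. Faure [F26] recently put it in operator form: the spherical part of the flow factors into a damped oscillator and the wave group $e^{\pm it\sqrt{\Delta-1/4}}$. These results all require a locally symmetric space.

Gutzwiller [Gu] and Voros [Vo] proposed that the zeros of $Z$ approximate the quantum levels of a general chaotic system. Whether this rule resolves individual levels has been debated in physics [PR, PS]. The best rigorous results I know without symmetry are the following.

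* Faure and Tsujii [FT17] proved that $Z$ is meromorphic on $\mathbb C$. They showed that its zeros in a half-plane $\operatorname{Im}k>-c$ satisfy $\operatorname{Im}k\to0$, and that they have the Weyl density up to multiplicative constants.
* They approximated the transfer operator by a quantization of the flow [FT24]. For Anosov maps, they compared the resulting operator with Toeplitz quantization [FT15]. An operator that agrees with $\sqrt\Delta$ to leading order, and whose spectrum is given by a zeta function, was announced as work in progress in [F24].
* Trace formulas hold up to times of order $\log k$ [JPT, Mo]. They resolve the spectrum of $\sqrt\Delta$ at scale $1/\log k$, whereas its mean spacing is of order $k^{-d}$.

None of these compares individual zeros with individual Laplace eigenvalues.

### New results

Write the volume of $\tilde N$ in polar coordinates about $o$ as $\Theta_o\,dr\,d\theta$, and put $a_o=\Theta_o^{-1/2}$. For a unit vector $v$ at $x$, with geodesic $\gamma_v$, define
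$$q(v)=\lim_{T\to\infty}\frac{\Delta a_o}{a_o}(x),\qquad o=\gamma_v(-T). \tag{1.1}$$
We show in §2 that the limit is uniform, so $q$ is a continuous real function on $SN$. Let $\bar q$ be its Liouville average. In curvature $-1$ we have $q\equiv d^2/4$.

Fix a positive (Friedrichs) quantization [Ta, Ch. VII; CdV]. This is a positive linear map $\operatorname{Op}:C(SN)\to\mathcal L(L^2(N))$ with $\operatorname{Op}(1)=1$, so that $\|\operatorname{Op}(p)\|\le\sup|p|$. For smooth $p$, it agrees with the usual quantization of the degree zero symbol $p$, up to an operator $H^{-1}\to L^2$ of norm $O(\|p\|_{C^m})$ for a fixed $m$. Let $\mu_1\le\mu_2\le\cdots$ be the eigenvalues of the self-adjoint operator
$$\Delta_q=\Delta-\operatorname{Op}(q).$$

**Theorem A.** *There are $c,\varepsilon>0$ with the following property. After finitely many are discarded, the zeros of $Z(-ik)$ in $\{\operatorname{Re}k>0,\ \operatorname{Im}k>-c\}$ can be listed with multiplicity as $(k_j)_{j\ge j_0}$ so that*
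$$k_j^2=\mu_j+O(\mu_j^{-\varepsilon}).$$

**Corollary B.** *With this labelling:*

1. $|\operatorname{Im}k_j|=O(|k_j|^{-1-2\varepsilon})$.
2. $\min q-o(1)\le\lambda_j-\operatorname{Re}k_j^2\le\max q+o(1)$. *In particular $k_j=\sqrt{\lambda_j}+O(\lambda_j^{-1/2})$.*
3. *We have $\bar q>0$ and*
$$\frac1J\sum_{j_0\le j\le J}|\lambda_j-\bar q-k_j^2|\longrightarrow0 .$$

By (3), the order of the error in (2) is optimal on every $N$. By (2) and [Bé], the zeros obey the same Weyl law as $\sqrt\Delta$, with remainder $O(k^d/\log k)$.

On a surface the mean spacing of the $\lambda_j$ is constant. So (3) says that the closed geodesics locate almost every eigenvalue to within a vanishing fraction of that spacing. In particular, the empirical distributions of any fixed number of consecutive spacings have the same limits for $(\lambda_j)$ and for $(\operatorname{Re}k_j^2)$. The random matrix conjecture for the spacings of $\Delta$ is thus equivalent to the same conjecture for $Z$.

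Theorem A rests on an exact statement. A *characteristic value* of a holomorphic Fredholm family is a point where it is not invertible. Its multiplicity is the order of vanishing of the determinant of a finite-dimensional Schur complement.

**Theorem C.** *There are $c,\varepsilon>0$ such that the following holds for every large $b$ and some $k_0$. On*
$$\Omega=\{\operatorname{Re}k>k_0,\ -c<\operatorname{Im}k<b\}$$
*there is a holomorphic family $V(k)\in\mathcal L(L^2(N))$ with $\|V(k)\|\le C|k|^{-2\varepsilon}$. The function $Z(-ik)$ is holomorphic in $\Omega$, and its zeros are exactly the characteristic values, with multiplicity, of*
$$\mathcal D(k)=\Delta_q-k^2-V(k):H^2(N)\to L^2(N).$$

### Method

We let the flow act on formal sums of WKB waves. Adding up their amplitudes gives a map $P$ into $L^2(N)$, which plays the role of the push-forward in [DFG]. An exact local identity intertwines the flow with the wave equation, up to a bounded term. Energy estimates then show that, at high frequency, whatever $P$ does not see is exponentially damped. This lets us transfer the whole resolvent to $L^2(N)$.

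Extending the flow by the curvature of wave fronts is an idea of [CV, FT17]. Testing along stable directions and mollifying the test function follows [GL]. Section 7 is a nonlinear analogue of a theorem of Kahan [Ka]. The results of [DG] that we need are stated in §6.

## 2. Jets of wave fronts

Suppose that the curvature lies in $[-\kappa_2^2,-\kappa_1^2]$. Fix $0<2\alpha<\kappa_1$ and $\beta>\kappa_2\coth\kappa_2$.

A *phase* is a smooth function $\varphi$ on an open subset of $\tilde N$ with $|\nabla\varphi|=1$. Its level sets are called *fronts*. Let $D$ be their Levi-Civita connection, and put
$$v=\nabla\varphi,\qquad y_0=\operatorname{Hess}\varphi|_{v^\perp},\qquad H=\operatorname{tr}y_0,\qquad y_i=D^iy_0 .$$
An *amplitude* $a$ is a complex section of
$$\mathcal T=\bigoplus_l\mathcal T_l,\qquad \mathcal T_l=\Lambda^l\big(v^{\perp*}\oplus\operatorname{Sym}^2v^{\perp*}\big).$$
Its scalar component is denoted $a^0$. The other components are covariant tensors of positive rank on the fronts. They are included for use in §6.

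A dot denotes the Lie derivative along $\nabla\varphi$. The transport operator is $Xa=\dot a+\frac12Ha$. For scalar $a$ we have $\Delta a=-\ddot a-H\dot a-\operatorname{tr}D^2a$, and therefore
$$\Delta a=-X^2a+La,\qquad L=-\operatorname{tr}D^2+\tfrac12\dot H+\tfrac14H^2. \tag{2.1}$$
Here $\dot H=-\operatorname{tr}y_0^2-\operatorname{Ric}(v,v)$.

The metric of the fronts has Lie derivative $2y_0$, and $\dot y_0=y_0^2-\mathsf R_v$, where $\mathsf R_v$ is the Jacobi curvature operator. By the Codazzi equation, $\dot D$ equals $y_1$ plus a curvature term. The terms containing $y_1$ therefore cancel in $\dot y_1=D\dot y_0+\dot Dy_0$. By induction, for $i\geq1$, $\dot y_i$ is a polynomial in $y_0,\dots,y_{i-1}$ with coefficients smooth on $SN$.

Suppose $Xa=0$ and put $z_i=D^ia/a^0$. In a parallel frame along a geodesic we obtain
$$\begin{aligned}y_0'&=-y_0^2-\mathsf R_v,\\ y_i'&=-y_0\cdot y_i+p_i(v,y_0,\dots,y_{i-1})\qquad(i\ge1),\\ z_i'&=-y_0\cdot z_i+\sum_{l<i}p_{il}(v,y_0,\dots,y_i)\,z_l .\end{aligned}\tag{2.2}$$
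Here $y_0\cdot{}$ is the sum of the actions of $y_0$ on the indices. When $y_0\ge2\alpha$, this term contracts a tensor of rank $p$ at rate at least $2\alpha p$.

The first equation points strictly into $\{2\alpha\le y_0\le\beta\}$. We round off this set to
$$U=\{(v,y_0):\operatorname{tr}(y_0-\alpha-\beta/2)^{2p}<(\beta/2-\alpha)^{2p}\},\qquad p\text{ large}.$$
The set $U$ has convex fibres and smooth boundary, and the flow points strictly into it. It contains $\{\kappa_1\le y_0\le\kappa_2\coth\kappa_2\}$.

Fix an integer $r$, and write $w_i=(y_i,z_i)$ and $w=(w_0,\dots,w_r)$, with real entries. Let $\mathcal J$ be the set of $(v,w)$ such that
$$(v,y_0)\in\bar U,\qquad z_0^0=1,\qquad|z_0-1|\le1,\qquad |y_i|\le b_i,\quad |z_i|\le b_i'\quad(1\le i\le r).$$
Choose $b_1,b_1',b_2,\dots$ successively large. By triangularity, (2.2) then defines a semiflow $\Phi_t$ on $\mathcal J$ over $G_t$, which is affine in $z$. We use the same notation on the universal cover.

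A phase is *admissible* if its $(v,y)$ satisfies these conditions strictly. We take the bounds so large that:

* every point of $U$ comes from an admissible phase;
* spheres of radius at least $1$ are admissible, and with the amplitude $a_o$ their jets lie in $\mathcal J$.

For $x\in\tilde N$ and $t\ge0$, let $\mathcal J(x,t)$ be the part of $\mathcal J$ over $G_{-t}(S_x\tilde N)$. For $t\geq 1$ this base is the inward normal field of a convex sphere, all of whose $y_i$ are bounded uniformly in $t$ by (2.2). For $t\le1$ we have compactness modulo $\Gamma$. So these submanifolds have uniformly bounded geometry and uniform tubular neighbourhoods. All $C^m$ norms are taken in uniform atlases.

**Lemma 2.1.** *The following hold uniformly in $x$ and $t,T\ge0$.*

(a) *Each derivative of positive order of $\Phi_T:\mathcal J(x,t+T)\to\mathcal J(x,t)$ is $O(e^{-\alpha T})$.*

(b) *For $l\ge1$, $\partial\Phi_T/\partial w_l$ and each of its derivatives along $\mathcal J(x,t+T)$ are $O(e^{-l\alpha T})$.*

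*Proof.* A tangent vector to $\mathcal J(x,t+T)$ projects to a Jacobi field that vanishes at time $t+T$. By Rauch comparison, this field and its derivative decay at rate $\kappa_1$ until that time.

The linearization of (2.2) is triangular in the order $y_0,z_0,y_1,z_1,\dots$, with diagonal part $-y_0\cdot{}$. Every variable has positive rank, since $z_0^0$ is fixed. This proves (a) for first derivatives. The variations that leave $v,w_0,\dots,w_{l-1}$ fixed form an invariant subbundle on which all ranks are at least $l$. On it the differential is $O(e^{-l\alpha T})$.

For higher derivatives, write $\Phi_T$ as a composition of steps of duration at most one. A derivative of order at least two is a sum over the steps $j$. Each term is the differential of the steps after $j$, applied to a bounded multilinear form in at least two lower derivatives of the steps before $j$. By induction the sum is at most $C\sum_je^{-\alpha(T-j)}e^{-2\alpha j}$. This proves (a).

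On the invariant subbundle, the differential is a product of one-step matrices. By (a), the derivatives of the $j$-th factor are $O(e^{-\alpha j})$. Each term of the Leibniz formula has boundedly many differentiated factors, and the products between them contribute $O(e^{-l\alpha T})$ in total. The sum over the positions of these factors converges. This proves (b). ∎

Regard $L$ as the function $-\operatorname{tr}z_2^0+\frac12\dot H+\frac14H^2$ on $\mathcal J$. The images under $\Phi_T$ of the fibres over $G_{-T}v$ are nested, and they have diameter $O(e^{-\alpha T})$. Since $Xa_o=0$, (2.1) shows that $\Delta a_o/a_o$ is the value of $L$ on the jet of the sphere. So (1.1) converges uniformly, to the value of $L$ at the intersection of these images.

Let $w_*$ be the point of the fibre with $y_0=\kappa_1\mathrm{Id}$, $z_0=1$ and all other components zero. The smooth functions $q_T(v)=L(\Phi_T(G_{-T}v,w_*))$ satisfy
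$$\sup|q-q_T|\le Ce^{-\alpha T},\qquad\|q_T\|_{C^m}\le C_me^{C_mT}. \tag{2.3}$$

## 3. A Banach space of beams

A *beam* is a pair $(\varphi,a)$ consisting of an admissible phase and a smooth compactly supported amplitude. After splitting $a$, we may assume that $\varphi$ is defined on a convex ball. Since $\varphi$ is convex, $x\mapsto\exp_x(t\nabla\varphi)$ is then an embedding for all $t\ge0$. Its Jacobian is $J_t=\exp\int_0^tH$.

Define $S_t(\varphi,a)$ by pushing forward $\varphi+t$ and $J_t^{-1/2}a$ under this embedding. Thus $S_t=e^{-tX}$, and $S_t$ preserves the $L^2$ norm of a scalar amplitude.

For a locally finite formal sum $u$ of beams, let $Pu$ be the sum of their scalar amplitudes $a^0$. A *state* is the sum of all $\Gamma$-translates of finitely many beams. For a state, $Pu$ is a function on $N$.

A *test operator* is a function $f(v,y,z)$ on the lifted $\mathcal J$ that is affine in $z$. It acts on beams by
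$$a\mapsto fa=a^0f\big(v,y,(D^ia/a^0)_{i\le r}\big).$$
This is a linear differential operator along the fronts with scalar values, so it is defined for all amplitudes. It has *order at most $l$* if it depends only on $v,w_0,\dots,w_l$. We have
$$fS_T=S_T\,(f\circ\Phi_T),\qquad X(fa)=f(Xa)+\big(\partial_t|_{t=0}f\circ\Phi_t\big)a. \tag{3.1}$$
Composition with $\Phi_T$ preserves the order. If $f$ has order $l<r$, the components of $D(fa)$ are given by test operators of order $l+1$, at the cost of one derivative of $f$.

We choose three constants, in the following order. The numbers $A_0,m_0$ come from Lemma 5.1 and depend only on $N$.

1. $A\ge A_0$ is so large that balls of radius $s$ in $\tilde N$ have volume $O(e^{As})$.
2. $r\ge4+2A/\alpha$.
3. $K\ge r+\dim\mathcal J+m_0+2$.

Let $B$ range over the balls in $\tilde N$ of a fixed radius, so small that $2B$ embeds in $N$. For a state $u$, set
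$$\|u\|=\sup_{t\ge0,\ B}\ e^{-At}\,\Big\|\sup_f|PS_t(fu)|\Big\|_{L^2(\tilde N)}. \tag{3.2}$$
The inner supremum is pointwise, over test operators supported over $B$ with $\|f\|_{C^K}\le1$. The norm is finite because $S_t$ preserves $L^2$ norms of scalar amplitudes. Let $\mathcal B$ be the Hausdorff completion.

Thanks to the weight $e^{-At}$, a smooth family of beams is continuous in this norm. Integrals of such families over compact sets therefore belong to $\mathcal B$, and their norm is still given by (3.2).

**Lemma 3.1.** *Fix a ball of radius $s$. At each $x$, take the supremum of $|PS_t(fu)(x)|$ over all $f$ supported over this ball with $\|f\|_{C^K(\mathcal J(x,t))}\le1$. The resulting function has $L^2(\tilde N)$ norm at most $Ce^{A(s+t)}\|u\|$.*

*Proof.* The value $PS_t(fu)(x)$ depends only on the restriction of $f$ to $\mathcal J(x,t)$. Extend this restriction with comparable $C^K$ norm, using the uniform tubular neighbourhood. Then cut the extension into $O(e^{As})$ pieces by a fixed partition of unity subordinate to balls $B$. ∎

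By (3.1), Lemma 2.1(a) and Lemma 3.1,
$$\|S_Tu\|\le Ce^{2AT}\|u\|.$$
So $S_t$ is a strongly continuous semigroup on $\mathcal B$ with generator $-X$. The states form a dense invariant space of smooth vectors, hence a core for each power of $X$.

For $\Gamma$-invariant $f$ we have $\|P(fu)\|_{L^2(N)}\le C\|f\|_{C^K}\|u\|$. Thus $P$ and $Q=PL$ are bounded from $\mathcal B$ to $L^2(N)$, and (2.1) gives the exact identity
$$\Delta P=-PX^2+Q\qquad\text{on }\operatorname{dom}X^2. \tag{3.3}$$

Finally, we expand the test operators in (3.2). Use a finite partition of unity in $v$, extend the coefficients from the convex $y$-domain, and take Fourier series in $(v,y)$. This gives
$$f=\sum_\nu c_\nu e_\nu,\qquad|c_\nu|\le C\langle\nu\rangle^{-K},\qquad\|e_\nu\|_{C^m}\le C_m\langle\nu\rangle^m. \tag{3.4}$$
Here $\nu$ ranges over finitely many copies of a lattice of rank at most $\dim\mathcal J$. The $e_\nu$ are smooth test operators supported over $2B$, and they do not depend on $f$.

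## 4. The main estimate

From now on $k$ lies in a fixed horizontal strip, and $h=1/\operatorname{Re}k$ is small and positive. Put
$$Y=X-ik,\qquad\|u\|_k=\|u\|+\|Yu\|.$$
The symbol $\|\cdot\|_*$ denotes a $C^m$ norm, where $m$ depends only on $N,r,K$ and may increase from line to line. Norms of functions on $N$ are $L^2$ norms. It suffices to prove the estimates of this section for states.

**Lemma 4.1.** *Let $p\in C^\infty(SN)$, and let $g$ be a smooth $\Gamma$-invariant test operator of order at most $r-1$. Then*
$$\|P(pgu)-\operatorname{Op}(p)P(gu)\|\le Ch\|p\|_*\|g\|_*\|u\|_k .$$

*Proof.* We may assume that $g$ is supported over a coordinate chart of $N$. Put $\xi_j=\langle\partial_j,v\rangle$. Then $\partial_j-\xi_j\nabla\varphi$ is tangent to the fronts, and $\nabla\varphi$ acts as $ik+Y-\frac12H$. By (3.1),
$$-ih\partial_jP(gu)=P(\xi_jgu)+O\big(h\|g\|_{C^{K+1}}\|u\|_k\big). \tag{4.1}$$
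For $\eta\in\mathbb R^{d+1}$, differentiate $e^{-\tau h\eta\cdot\partial}P(e^{i\tau\eta\cdot\xi}gu)$ in $\tau\in[0,1]$. Translations are unitary, so (4.1) yields
$$P(e^{i\eta\cdot\xi}gu)=e^{h\eta\cdot\partial}P(gu)+O\big(h\langle\eta\rangle^{K+2}\|g\|_*\|u\|_k\big).$$

Extend $p$ homogeneously of degree zero. Take $\chi\in C_c^\infty(\mathbb R^{d+1}\setminus0)$ equal to one on the unit covectors over the chart, and put $\psi=P(gu)$. Multiplication by functions of $x$ commutes with $P$. Fourier inversion in $\xi$ therefore gives, with the norms in the error terms suppressed,
$$P(pgu)=p(x,-i\partial)\,\chi(-ih\partial)\psi+O(h).$$
The case $p=1$ says that $\psi=\chi(-ih\partial)\psi+O(h)$. In particular $\|\psi\|_{H^{-1}}=O(h)$. We may thus drop $\chi$ and replace $p(x,-i\partial)$ by $\operatorname{Op}(p)$. ∎

**Lemma 4.2.** *There is $m_1$ with the following property. Let $g$ be as in Lemma 4.1, and suppose that $|\partial_w^mg|\le\eta$ for $0\le m\le m_1$. Then*
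$$\|P(gu)\|\le C\eta\|u\|+Ch\|g\|_*\|u\|_k.$$

*Proof.* Trivialize $\mathcal J$ locally over $SN$ and take Fourier series in $y$ alone. This gives $g=\sum_\nu p_\nu(v)f_\nu$, with fixed test operators $f_\nu$ of order at most $r-1$, where
$$\|f_\nu\|_{C^m}\le C_m\langle\nu\rangle^m,\qquad\sup|p_\nu|\le C\eta\langle\nu\rangle^{-m_1}.$$
Apply Lemma 4.1 to each term. The main terms satisfy $\|\operatorname{Op}(p_\nu)P(f_\nu u)\|\le C\eta\langle\nu\rangle^{K-m_1}\|u\|$, which is summable for large $m_1$. The errors are summable when $\|g\|_*$ includes enough derivatives. ∎

**Lemma 4.3.** *Let $g$ be a smooth test operator of order at most $r-2$, and let $t,T\ge0$.*

(a) *If $g$ is $\Gamma$-invariant, then*
$$\|PS_T(gu)\|\le C\|P(gu)\|+Che^{CT}\|g\|_*\|u\|_k.$$

(b) *If $g$ is supported over $G_{-T}(S(2B))$, and $\bar g$ is the sum of its $\Gamma$-translates, then*
$$e^{-At}\|PS_{t+T}(gu)\|_{L^2(\tilde N)}\le C\|P(\bar gu)\|+Che^{CT}\|g\|_*\|u\|_k.$$

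*Proof.* Put $\psi(\sigma)=PS_\sigma(gu)$. We work on $N$ in case (a) and on $\tilde N$ in case (b). By (2.1) and (3.1),
$$(\partial_\sigma^2+\Delta)\psi=PS_\sigma\big((L\circ\Phi_\sigma)\,gu\big),$$
$$\partial_\sigma\psi+ik\psi=-PS_\sigma\big(gYu+(\partial_t|_{t=0}g\circ\Phi_t)u\big).$$
By Lemma 2.1(a), the second order operator $L\circ\Phi_\sigma$ has coefficients bounded in $C^K(\mathcal J(x,\sigma))$. Its product with $g$ is therefore a test operator of order at most $r$, whose norm in that space is at most $C\|g\|_*$. By Lemma 3.1, both right-hand sides have norm at most
$$Ce^{2A\sigma}\|g\|_*\|u\|_k\ \text{ in case (a)},\qquad Ce^{A(T+\sigma)}\|g\|_*\|u\|_k\ \text{ in case (b)}. \tag{4.2}$$

Let $e(\sigma)=(\|\partial_\sigma\psi\|^2+\|\nabla\psi\|^2)^{1/2}$. By the energy inequality, $e$ grows at a rate bounded by (4.2). By the second identity, $|k|\,\|\psi(\sigma)\|$ is at most $e(\sigma)$ plus (4.2).

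In case (a), the second identity, (4.1) and Lemma 4.1 give
$$he(0)\le C\|P(gu)\|+Ch\|g\|_*\|u\|_k .$$
Hence $he(T)$ is bounded by the right side of (a), and (a) follows.

In case (b), the Cauchy data of $\psi$ at time $T$ are supported in $2B$. Their energy on $\tilde N$ equals the energy on $N$ of their periodization. We have just bounded the latter, with $\bar g$ in place of $g$. Integrating (4.2) from $T$ to $T+t$ proves (b). ∎

Put $Q'=Q-\operatorname{Op}(q)P$.

**Proposition 4.4.** *For all $T\ge0$ and $u\in\operatorname{dom}X$,*
$$\|S_Tu\|\le C\|Pu\|+C(e^{-\alpha T}+he^{CT})\|u\|_k, \tag{4.3}$$
$$\|Q'S_Tu\|\le C(e^{-\alpha T}+he^{CT})\|u\|_k. \tag{4.4}$$

*Proof.* Put $\delta=e^{-\alpha T}$. For $f$ as in (3.2), we must estimate
$$PS_t(fS_Tu)=PS_{t+T}((f\circ\Phi_T)u).$$

*Step 1: smoothing.* Mollify (3.4) by setting $f_1=\sum\chi(\delta\nu)c_\nu e_\nu$, where $\chi\in C_c^\infty$ equals one near zero. Then
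$$\|f-f_1\|_{C^m}\le C\delta^{K-m}\quad(m\le K),\qquad\|f_1\|_{C^{K+1}}\le C\delta^{-1}.$$
By the chain rule and Lemma 2.1(a), $(f-f_1)\circ\Phi_T$ is $O(\delta^K)$ in $C^K(\mathcal J(x,t+T))$.

*Step 2: lowering the order.* Let $\pi:\mathcal J\to\mathcal J$ set $w_{r-1}$ and $w_r$ to zero. Integrate the derivative of $f_1\circ\Phi_T$ along the segment from $\pi w$ to $w$. By Lemma 2.1(b), the difference $f_1\circ\Phi_T-f_1\circ\Phi_T\circ\pi$ is $O(\delta^{r-2})$ in the same norm.

By Lemma 3.1, the errors from Steps 1 and 2 contribute at most $C\delta^{r-2}e^{2AT}\|u\|\le C\delta\|u\|$ to $\|S_Tu\|$.

*Step 3: the main term.* What remains is bounded pointwise, independently of $f$, by
$$C\sum_{|\nu|\le C/\delta}\langle\nu\rangle^{-K}|PS_{t+T}(g_\nu u)|,\qquad g_\nu=e_\nu\circ\Phi_T\circ\pi .$$
Each $g_\nu$ satisfies the hypotheses of Lemma 4.3(b), and $\|g_\nu\|_*\le Ce^{CT}$. It therefore remains to bound $P(\bar g_\nu u)$.

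Put $p_\nu(v)=\bar g_\nu(v,w_*)$. The translates of $g_\nu$ have disjoint supports, so $|p_\nu|\le C$. By Lemma 2.1(a), and because $\langle\nu\rangle\delta\le C$, the fibre derivatives of $\bar g_\nu$ of each positive order are $O(\langle\nu\rangle\delta)$. The same bound holds for $\bar g_\nu-p_\nu$ itself, since the fibres are convex. Apply Lemma 4.1 to $p_\nu$ and Lemma 4.2 to $\bar g_\nu-p_\nu$. We get
$$\|P(\bar g_\nu u)\|\le C\|Pu\|+C\langle\nu\rangle\delta\|u\|+Che^{CT}\|u\|_k .$$
Since $\sum\langle\nu\rangle^{1-K}<\infty$, this proves (4.3).

*Step 4: proof of (4.4).* The test operator $g=(L-q_T)\circ\Phi_T$ has order two and vanishes at $w_*$. Its fibre derivatives are $O(\delta)$. By Lemmas 4.3(a) and 4.2,
$$\|QS_Tu-P(q_TS_Tu)\|=\|PS_T(gu)\|\le C(\delta+he^{CT})\|u\|_k.$$
By Lemma 4.1, $P(q_TS_Tu)=\operatorname{Op}(q_T)PS_Tu+O(he^{CT}\|u\|_k)$. By (2.3), replacing $q_T$ by $q$ costs $C\delta\|PS_Tu\|$. This last term is bounded by Lemma 4.3(a) with $g=1$. ∎

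## 5. Transferring the resolvent to $L^2(N)$

Let $\Lambda=\sqrt\Delta$. Fix $\rho\in C_c^\infty(1,2)$ with integral one, and put $\hat\rho(\tau)=\int\rho(t)e^{-it\tau}dt$. We lift $\psi\in L^2(N)$ to $\mathcal B$ by superposing spherical waves:
$$E\psi=\Big(\frac k{2\pi i}\Big)^{d/2}\int_{\tilde N}\psi(o)\,\big(\varphi_o,\ \rho(\varphi_o)e^{ik\varphi_o}a_o\big)\,do,\qquad\varphi_o=\operatorname{dist}(o,\cdot).$$
The operator $E$ is holomorphic in $k$.

**Lemma 5.1.** *We have $\|E\psi\|_k\le C\|\psi\|$ and $\|PE-\hat\rho(\Lambda-k)\|\le Ch$.*

*Proof.* The operator $YE$ is $E$ with $\rho'$ in place of $\rho$, so it suffices to bound $\|E\psi\|$. Put $\ell=\operatorname{dist}(o,x)$. The map $\psi\mapsto PS_t(e_\nu E\psi)$ has kernel
$$(k/2\pi i)^{d/2}\,e^{ik(\ell-t)}\rho(\ell-t)\,a_o(x)\,e_\nu .$$
Here $e_\nu$ is evaluated on the jet of the sphere of radius $\ell-t\in[1,2]$ about $o$, in the direction of $x$. The point $o$ is confined to a ball of bounded radius.

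The mixed Hessian of $\ell$ has rank $d$, and its nonzero singular values are at least $C^{-1}e^{-\kappa_2t}$. The derivatives of any fixed order of $\ell$, of $a_o$ and of the direction grow at most exponentially in $t$. Cut the kernel into exponentially small pieces, freeze one variable on each side, and apply Hörmander's $L^2$ bound for nondegenerate oscillatory integrals [Hö]. This gains the factor $h^{d/2}$.

The $TT^*$ proof of that bound uses a number of derivatives depending only on $d$. Its constant is polynomial in their bounds and in the inverse of the Hessian determinant. Hence
$$\|PS_t(e_\nu E\psi)\|_{L^2(\tilde N)}\le C\langle\nu\rangle^{m_0}e^{A_0t}\|\psi\|,$$
where $A_0,m_0$ depend only on $N$. Summing with (3.4) proves the first claim.

Up to $O(h^\infty)$, the operator $\hat\rho(\Lambda-k)$ equals $2\int\rho(t)e^{ikt}\cos(t\Lambda)\,dt$. By the Hadamard parametrix on $\tilde N$ [Bé], its kernel is the periodization of a finite sum
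$$e^{ik\ell}\sum_{j\ge0}k^{d/2-j}u_j(x,o),\qquad u_0=(2\pi i)^{-d/2}\rho(\ell)\,a_o(x),$$
up to a uniform error $O(h)$. The $u_j$ are smooth and supported in $1<\ell<2$. The term $j=0$ is $PE$. The other terms have norm $O(h)$, by Hörmander's bound again. ∎

Put $\mathcal A=\int\rho(t)e^{-tY}dt$, where $e^{-tY}=e^{ikt}S_t$. Integration by parts shows that $\|Y^j\mathcal A\|\le C_j$ for all $j$.

**Lemma 5.2.** $\|P(\mathcal A-EP)\mathcal Au\|\le Ch\|u\|$.

*Proof.* Suppose that $\|Y^ju'\|=O(1)$ for $j\le3$. By (3.3),
$$(\Lambda-k)Pu'=(\Lambda+k)^{-1}\big(Qu'-PY^2u'-2ikPYu'\big).$$
Since $\|(\Lambda+k)^{-1}\|\le h$, this is $O(1)$. The same holds with $Yu'$ in place of $u'$. Hence
$$2k(\Lambda+k)^{-1}PYu'=PYu'-(\Lambda+k)^{-1}(\Lambda-k)PYu'=PYu'+O(h).$$
It follows that $(\Lambda-k)Pu'=-iPYu'+O(h)$.

Apply this to $u'=e^{-tY}\mathcal Au$ for $0\le t\le2$. It shows that the $t$-derivative of $e^{it(\Lambda-k)}Pe^{-tY}\mathcal Au$ is $O(h\|u\|)$. Thus
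$$P\mathcal A^2u=\hat\rho(\Lambda-k)P\mathcal Au+O(h\|u\|).$$
Now use Lemma 5.1. ∎

Let $\Omega$ be as in Theorem C, with $c=\alpha/4$. Take $b$ larger than $2A$ and larger than the abscissas of convergence in §6. Take $k_0$ large.

**Proposition 5.3.** *There are $\varepsilon>0$ and holomorphic families $F_1:\mathcal B\to\mathcal B$ and $F_2:L^2(N)\to\mathcal B$ on $\Omega$ such that*
$$F_1Y+F_2P=1\ \text{ on }\operatorname{dom}X,\qquad\|F_1\|\le Ch^{-1/2},\qquad\|Q'F_2\|\le Ch^{2\varepsilon}.$$

*Proof.* We average the flow over times near $\theta\log|k|$, where $\theta>0$ is small, in a way that is holomorphic in $k$. Let $\rho_k(t)$ be the multiple of $e^{-(t-\theta\log k)^2}$ with integral one over $[0,\infty)$. Put
$$\mathcal W=\int_0^\infty\rho_k(t)e^{-tY}dt.$$
For each real $\tau$ we have $\int_0^\infty|\rho_k(t)|e^{\tau t}dt\le C_\tau h^{-\tau\theta}$. Also $|e^{ikt}|\le e^{\alpha t/4}$ on $\Omega$. With $\varepsilon=\alpha\theta/4$ and $\theta$ small, Proposition 4.4 therefore gives
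$$\|\mathcal Wu\|\le Ch^{-\varepsilon}\|Pu\|+Ch^{3\varepsilon}\|u\|_k,\qquad\|Q'\mathcal Wu\|\le Ch^{3\varepsilon}\|u\|_k. \tag{5.1}$$

Integration by parts gives $1-\mathcal A=M_0Y$ and $1-\mathcal W=M_1Y$, where
$$M_0=\int_0^\infty\Big(\int_t^\infty\rho\Big)e^{-tY}dt,\qquad M_1=\int_0^\infty\Big(\int_t^\infty\rho_k\Big)e^{-tY}dt.$$
We have $\|M_0\|\le C$, and $\|M_1\|+\|\mathcal W\|\le Ch^{-1/2}$ if $\theta$ is small.

Let $\mathcal E=\mathcal W(\mathcal A-EP)\mathcal A$. By (5.1) and Lemmas 5.1 and 5.2, $\|\mathcal E\|\le Ch^{3\varepsilon}$. Direct expansion shows that
$$1-\mathcal E=\big(M_1+\mathcal W(1+\mathcal A-EP)M_0\big)Y+\mathcal WEP .$$
Multiply on the left by $(1-\mathcal E)^{-1}$. This defines $F_1$, with the stated bound, and $F_2=(1-\mathcal E)^{-1}\mathcal WE$. By (5.1), $\|F_2\|\le Ch^{-\varepsilon}$. Finally,
$$Q'F_2=Q'\mathcal WE+Q'\mathcal EF_2=O(h^{2\varepsilon}).\qquad∎$$

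Define $V(k)=Q'F_2$ and $\mathcal D(k)=\Delta_q-k^2-V(k)$. This holomorphic Fredholm family is invertible when $|\operatorname{Im}k^2|>\|V\|$. So $\mathcal D^{-1}$ is meromorphic on $\Omega$, with principal parts of finite rank.

For $\operatorname{Im}k>2A$, let $R=Y^{-1}=\int_0^\infty e^{ikt}S_t\,dt$. Identity (3.3) can be written
$$(\Delta_q-k^2)P=Q'-P(X+ik)Y.$$
Together with Proposition 5.3, it gives the following identities on $\operatorname{dom}X$:
$$R=F_1+F_2PR,\qquad\mathcal DPR=\mathcal I,\qquad\text{where }\ \mathcal I=Q'F_1-P(X+ik).$$
Consequently
$$R=F_1+F_2\,\mathcal D^{-1}\mathcal I. \tag{5.2}$$
This formula continues $R:\operatorname{dom}X\to\mathcal B$ meromorphically to $\Omega$, and the identity $PR=\mathcal D^{-1}\mathcal I$ persists.

Conversely, we can express $\mathcal D^{-1}$ through $R$. By Lemma 5.1,
$$\tfrac i{2k}\mathcal IE=\hat\rho(\Lambda-k)+O(h^{1/2}).$$
Since $\hat\rho(0)=1$, the family $F_3=(1-\hat\rho(\Lambda-k))(\Lambda^2-k^2)^{-1}$ is holomorphic. It has norm $O(h)$ on $L^2$, so $\mathcal DF_3=1-\hat\rho(\Lambda-k)+O(h)$. Hence the holomorphic family
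$$F_4=\tfrac i{2k}\mathcal IE+\mathcal DF_3=1+O(h^{1/2})$$
is invertible, and
$$\mathcal D^{-1}=\big(\tfrac i{2k}PRE+F_3\big)F_4^{-1}. \tag{5.3}$$

## 6. Proof of Theorem C

We use the following results of Dyatlov and Guillarmou [DG, Theorems 1, 2 and 4].

> Let $\bar U$ be a compact manifold with a nonsingular smooth flow that is transverse to the boundary and has a hyperbolic trapped set. Let $e^{-t\mathbf X}$ be the push-forward of bundle-valued densities by a smooth linear lift of the flow. Then
> $$\mathbf R(s)=\int_0^\infty e^{-t(\mathbf X+s)}dt:C_c^\infty(U)\to\mathscr D'(U)$$
> continues meromorphically to $\mathbb C$. Its principal part at $s_0$ is a finite sum
> $$\sum_{j\ge1}(-1)^{j-1}(\mathbf X+s_0)^{j-1}\Pi\,(s-s_0)^{-j},$$
> where $\Pi$ is a finite rank projector commuting with $\mathbf X$. The series
> $$\sum_{\gamma,m}\ell_\gamma e^{-sm\ell_\gamma}\frac{\operatorname{tr}\mathsf M_\gamma^m}{|\det(1-\tilde{\mathcal P}_\gamma^m)|}$$
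> also continues meromorphically, with residue $\operatorname{rank}\Pi$ at $s_0$. Here $\mathsf M_\gamma$ is the monodromy of the lift, and $\tilde{\mathcal P}_\gamma$ is the forward linearized Poincaré map.

We apply this to the set $U$ of §2. Its trapped set is the graph over $SN$ of the second fundamental form of the unstable horospheres. This set is hyperbolic, because $G_t$ is Anosov and the fibres are contracted. Its closed orbits correspond bijectively to those of $G_t$.

We lift the flow to $\mathcal T_l$ by Lie transport of tensors, multiplied by $J_t^{1/2}$. Fix $k_*\in\Omega$, and let $r_l$ be the rank of the corresponding projector at $s_0=-ik_*$.

**The order of $Z$.** Consider a closed orbit, possibly iterated. Let $\mathsf A$ be the transport of covectors on the unstable horosphere around it. The eigenvalues of $\mathsf A$ lie in the open unit disc, and the Jacobian is $J=|\det\mathsf A|^{-1}$. By (2.2), the derivative of the return map in the $y_0$ direction is $\operatorname{Sym}^2\mathsf A$. Therefore
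$$|\det(1-\mathcal P)|=J\det(1-\mathsf A)^2,\qquad|\det(1-\tilde{\mathcal P})|=|\det(1-\mathcal P)|\det(1-\operatorname{Sym}^2\mathsf A).$$
The alternating sum of the weights is thus
$$\sum_l(-1)^l\frac{J^{1/2}\operatorname{tr}\Lambda^l(\mathsf A\oplus\operatorname{Sym}^2\mathsf A)}{|\det(1-\tilde{\mathcal P})|}=\frac1{J^{1/2}\det(1-\mathsf A)}=|\det(1-\mathcal P)|^{-1/2}.$$
So the alternating sum of the series is $Z'/Z$, and
$$\operatorname{ord}_{s_0}Z=\sum_l(-1)^lr_l. \tag{6.1}$$

**Comparison of the resolvents.** A beam defines a $\mathcal T$-valued measure on $U$, namely the image of $a\,dx$ under $x\mapsto(v,y_0)$. For a state $u$, call the resulting measure $\iota u$. Smooth sections $f$ of $\mathcal T^*$ are test operators of order zero, and
$$\langle\iota u,f\rangle=\int_NP(fu)\,dx.$$
So $\iota$ extends continuously from $\mathcal B$ to the distributions supported in $\bar U$. We have $\iota S_t=e^{-t\mathbf X}\iota$, and $Pu$ is the push-forward to $N$ of the scalar part of $\iota u$.

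Let $\mathcal B_0=\{u\in\operatorname{dom}X:\iota u\in C_c^\infty(U)\}$. We claim that $\mathcal B_0$ is dense in $\operatorname{dom}X$ and that $\iota\mathcal B_0=C_c^\infty(U)$.

Take an admissible phase near a point $x_0$. Perturb its front through $x_0$ by graphs of small polynomials $\vartheta$ of degree at most two that vanish at $x_0$. The signed distance functions $\varphi_\vartheta$ are admissible near $x_0$, and $(\vartheta,x)\mapsto(v,y_0)$ is a local diffeomorphism into $U$. So the integrals
$$\int(\varphi_\vartheta,a_\vartheta)\,d\vartheta,$$
with $a_\vartheta(x)$ smooth and of small support, define elements of $\mathcal B_0$. Their images include every smooth density supported near the given point of $U$. Approximate identities in $\vartheta$ recover the beams with the original phase, in the graph norm of $X$. Partitions of unity now prove both claims.

For $u\in\mathcal B_0$, analytic continuation from large $\operatorname{Im}k$ gives
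$$\iota R(k)u=\mathbf R(-ik)\,\iota u. \tag{6.2}$$
Both sides are supported in a compact subset of $U$ that depends only on $u$.

**Multiplicities.** For a meromorphic family $F(k)$ of linear maps, let $\deg F$ be the dimension of the space of principal parts at $k_*$ of $F(k)u(k)$, where $u$ ranges over vector-valued polynomials. This number has three elementary properties.

* It is unchanged when a holomorphic family is added to $F$.
* It does not increase when $F$ is composed with holomorphic families.
* For continuous maps, it is unchanged by restriction to a dense subspace, because finite-dimensional spaces are closed.

By the Smith normal form of a Schur complement, $\deg\mathcal D^{-1}$ is the multiplicity of $k_*$ as a characteristic value. For the resolvent on $\mathcal T_l$, the principal parts are exactly the sums $\sum_j(-1)^{j-1}(\mathbf X+s_0)^{j-1}\phi\,(s-s_0)^{-j}$ with $\phi\in\operatorname{Ran}\Pi$. Its degree is therefore $r_l$.

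Use (5.3) for the first inequality below, (6.2) and the claim for the middle steps, and (5.2) for the last:
$$\deg\mathcal D^{-1}\le\deg PR\le r_0\le\sum_lr_l=\deg\iota R\le\deg R\le\deg\mathcal D^{-1}.$$
All these numbers are thus equal, and $r_l=0$ for $l\ge1$. By (6.1), $\operatorname{ord}_{s_0}Z=\deg\mathcal D^{-1}$. This proves Theorem C. ∎

## 7. Proof of Theorem A

The spectrum of $\Delta_q$ need not have gaps larger than $\|V\|$, so Rouché's theorem alone does not give a matching. We instead bound the number of characteristic values that cross a given line.

Put $\zeta=k^2$ and $\mathcal D_\tau(\zeta)=\Delta_q-\zeta-\tau V$ for $0\le\tau\le1$. The characteristic values move continuously with $\tau$. By self-adjointness, they stay within $\|V\|$ of $\operatorname{Spec}\Delta_q$.

Call a large real $\omega$ *regular* if no characteristic value of $\mathcal D_0$ or $\mathcal D_1$ has real part $\omega$. Let $\operatorname{Fl}(\omega)$ be the net number of characteristic values that cross the line $\operatorname{Re}\zeta=\omega$ from right to left as $\tau$ goes from $0$ to $1$. Set
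$$n_0(\omega)=\#\{j:\mu_j<\omega\},\qquad n_1=n_0+\operatorname{Fl}.$$
The increments of $n_1$ count the characteristic values of $\mathcal D_1$ by their real parts. In particular, $n_1$ is nondecreasing.

Fix a large regular $\omega$. Let $\delta=C\omega^{-\varepsilon}$ bound $\|V\|$ for $|\operatorname{Re}\zeta-\omega|\le2$. Write $n(I)$ for the number of $\mu_j$ in an interval $I$.

**Lemma 7.1.** *There is an absolute constant $C_0$ such that every interval $I\subset[\omega-1,\omega+1]$ of length $3C_0\delta$ contains a regular point $\omega'$ with $|\operatorname{Fl}(\omega')|\le n(I)/2$.*

*Proof.* Take $C_0\ge100$. Let $I'$ be the middle third of $I$, and let $\Delta_I$ be the restriction of $\Delta_q$ to its spectral subspace for $I$. For $\zeta$ within $C_0\delta/2$ of $I'$, the complementary block of $\mathcal D_\tau$ has an inverse of norm at most $4/(C_0\delta)$. The Schur complement is then a holomorphic matrix
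$$M_\tau(\zeta)=\Delta_I-\zeta-V_\tau(\zeta),\qquad\|V_\tau\|\le2\delta,\qquad V_0=0.$$

For regular $\omega'\in I'$, put
$$\zeta_\pm=\omega'\pm4i\delta,\qquad\sigma(\omega')=\sum_{\mu_j\in I}\frac\delta{|\zeta_+-\mu_j|}.$$
By the argument principle, $\operatorname{Fl}(\omega')$ is, up to sign, the winding number of $\det M_\tau(\zeta)$ around the boundary of $[\zeta_-,\zeta_+]\times[0,1]$.

On the sides $\zeta=\zeta_\pm$, the matrix $V_\tau(\Delta_I-\zeta_\pm)^{-1}$ has norm at most $\frac12$ and trace norm at most $2\sigma$. The argument of the determinant therefore changes by at most $4\sigma$ on each of these sides.

On the sides $\tau=0,1$, consider $f(\zeta)=\det M_\tau(\zeta)/\det M_\tau(\zeta_+)$. For $|\zeta-\zeta_+|\le16\delta$,
$$\log|f(\zeta)|\le\|M_\tau(\zeta)-M_\tau(\zeta_+)\|\,\|M_\tau(\zeta_+)^{-1}\|_{\rm tr}\le40\sigma .$$
We use Backlund's argument. Apply Jensen's formula to the holomorphic function
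$$\tfrac12\big(f(\zeta)+\overline{f(2\omega'-\bar\zeta)}\big),$$
which equals $1$ at $\zeta_+$ and equals $\operatorname{Re}f$ on the segment. It shows that $\operatorname{Re}f$ has at most $40\sigma/\log2$ zeros on the segment. Hence $\arg f$ changes there by at most $C(1+\sigma)$.

If no $\mu_j$ lies within $\delta$ of $\omega'$, nothing crosses the line and $\operatorname{Fl}(\omega')=0$. Otherwise $\sigma\ge\frac15$. In both cases $|\operatorname{Fl}(\omega')|\le C\sigma(\omega')$, with an absolute constant $C$. The mean of $\sigma$ over $I'$ is at most $Cn(I)(\log C_0)/C_0$. The lemma follows for large $C_0$. ∎

Place consecutive half-open intervals $I_1,\dots,I_m$ of length $3C_0\delta$ immediately to the right of $\omega$, with $m=\lceil C\log\omega\rceil$. By Weyl's law, $n(I_1)$ is polynomially bounded in $\omega$. So, if $C$ is large, the inequality $n(I_{l+1})<\lfloor n(I_l)/2\rfloor$ fails for some $l<m$.

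For this $l$, take $\omega'\in I_l$ from Lemma 7.1. Since the flux is an integer,
$$n_1(\omega)\le n_1(\omega')\le n_0(\omega')+n(I_{l+1})\le n_0(\omega+3mC_0\delta).$$
The symmetric argument on the left gives a lower bound. Thus
$$n_0(\omega-\eta)\le n_1(\omega)\le n_0(\omega+\eta),\qquad\eta=C\omega^{-\varepsilon}\log\omega .$$

By Theorem C, we can label the high zeros of $Z(-ik)$ in order of $\operatorname{Re}k^2$ so that $n_1$ is their counting function. The last inequality then says that
$$\operatorname{Re}k_j^2=\mu_j+O(\mu_j^{-\varepsilon}\log\mu_j).$$
Also $|\operatorname{Im}k_j^2|\le\|V(k_j)\|$. Only finitely many zeros have been omitted, because $Z$ is meromorphic and has no zeros with $\operatorname{Im}k\ge b$. Decreasing $\varepsilon$ proves Theorem A. ∎

## 8. Proof of Corollary B

Part (1) follows from $\operatorname{Im}k_j^2=2\operatorname{Re}k_j\operatorname{Im}k_j$. Part (2) follows from the min–max principle, since $\min q\le\operatorname{Op}(q)\le\max q$.

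For (3), consider the analytic self-adjoint family $\Delta-\tau\operatorname{Op}(q)$. First order perturbation theory gives
$$\lambda_j-\mu_j-\bar q=\int_0^1\langle\operatorname{Op}(q-\bar q)\psi_j^\tau,\psi_j^\tau\rangle\,d\tau,$$
where $(\psi_j^\tau)_j$ is a suitable ordered orthonormal eigenbasis for almost every $\tau$. By dominated convergence and uniform approximation, it suffices to prove the following for fixed $\tau$ and smooth $p$ of mean zero:
$$\frac1J\sum_{j\le J}|\langle\operatorname{Op}(p)\psi_j^\tau,\psi_j^\tau\rangle|^2\to0. \tag{8.1}$$

This is the usual quantum ergodicity argument [CdV], applied to quasimodes. We have $\|(\Delta-\lambda_j)\psi_j^\tau\|\le2\sup|q|$, so $\|(\Lambda-\sqrt{\lambda_j})\psi_j^\tau\|\to0$. For fixed $T$, we may therefore replace $\operatorname{Op}(p)$ in (8.1) by
$$O_T=\frac1T\int_0^Te^{it\Lambda}\operatorname{Op}(p)e^{-it\Lambda}dt.$$
Let $\Pi_J$ be the spectral projector of $\Delta$ on $[0,2\lambda_J]$. For $j\le J$ we have $\|(1-\Pi_J)\psi_j^\tau\|\le C/\lambda_J$. By Egorov's theorem and the local Weyl law, the upper limit in (8.1) is therefore at most
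$$\limsup_{J\to\infty}\frac1J\|O_T\Pi_J\|_{\rm HS}^2\le C\Big\|\frac1T\int_0^Tp\circ G_t\,dt\Big\|^2_{L^2(SN)}.$$
This tends to zero as $T\to\infty$, by ergodicity. Together with Theorem A, this proves the limit in (3).

It remains to compute $\bar q$. On a sphere about $o$, the measure $a_o^2\,d\mathrm{area}$ is the solid angle $d\theta$. Integration by parts gives
$$\int-\frac{\operatorname{tr}D^2a_o}{a_o}\,d\theta=\int|D\log a_o|^2\,d\theta .$$
Averaging over $o\in N$ turns $d\theta$ into the Liouville measure, which is flow invariant. In the limit of large radius, the term $\dot H$ in (2.1) is a derivative along the flow, so it has mean zero. The radial derivative of $\log a_o$ is $-H/2$, and $H\ge d\kappa_1$. With $dv$ the Liouville probability measure, we conclude that
$$\bar q=\lim_{T\to\infty}\int_{SN}\big|\nabla\log a_{\gamma_v(-T)}\big|^2(\gamma_v(0))\,dv\ \ge\ \frac{d^2\kappa_1^2}4>0 .$$
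On a hyperbolic surface this constant is Selberg's $\frac14$. ∎

## References

[Bé] P. Bérard, *On the wave equation on a compact Riemannian manifold without conjugate points*, Math. Z. 155 (1977).

[CdV] Y. Colin de Verdière, *Ergodicité et fonctions propres du laplacien*, Comm. Math. Phys. 102 (1985).

[CV] P. Cvitanović, G. Vattay, *Entire Fredholm determinants for evaluation of semiclassical and thermodynamical spectra*, Phys. Rev. Lett. 71 (1993).

[DFG] S. Dyatlov, F. Faure, C. Guillarmou, *Power spectrum of the geodesic flow on hyperbolic manifolds*, Anal. PDE 8 (2015).

[DG] S. Dyatlov, C. Guillarmou, *Pollicott–Ruelle resonances for open systems*, Ann. Henri Poincaré 17 (2016); arXiv:1410.5516.

[F24] F. Faure, *From geodesic flow to wave dynamics on an Anosov manifold*, lecture on joint work with M. Tsujii, Collège de France, February 2024.

[F26] F. Faure, *From geodesic flow to wave dynamics on hyperbolic surfaces*, arXiv:2605.28243.

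[FT15] F. Faure, M. Tsujii, *Prequantum transfer operator for symplectic Anosov diffeomorphism*, Astérisque 375 (2015).

[FT17] F. Faure, M. Tsujii, *The semiclassical zeta function for geodesic flows on negatively curved manifolds*, Invent. Math. 208 (2017).

[FT24] F. Faure, M. Tsujii, *Micro-local analysis of contact Anosov flows and band structure of the Ruelle spectrum*, arXiv:2102.11196.

[GHW] C. Guillarmou, J. Hilgert, T. Weich, *High frequency limits for invariant Ruelle densities*, arXiv:1803.06717.

[GL] S. Gouëzel, C. Liverani, *Banach spaces adapted to Anosov systems*, Ergodic Theory Dynam. Systems 26 (2006).

[Gu] M. Gutzwiller, *Periodic orbits and classical quantization conditions*, J. Math. Phys. 12 (1971).

[Hö] L. Hörmander, *Oscillatory integrals and multipliers on $FL^p$*, Ark. Mat. 11 (1973).

[JPT] D. Jakobson, I. Polterovich, J. Toth, *A lower bound for the remainder in Weyl's law on negatively curved surfaces*, Int. Math. Res. Not. (2008).

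[Ka] W. Kahan, *Spectra of nearly Hermitian matrices*, Proc. Amer. Math. Soc. 48 (1975).

[Mo] J. Moy, *A long time Gutzwiller trace formula for perturbations of Schrödinger operators near Anosov energy levels*, arXiv:2610.09046.

[PR] T. Prosen, M. Robnik, *Failure of semiclassical methods to predict individual energy levels*, J. Phys. A 26 (1993).

[PS] H. Primack, U. Smilansky, *On the accuracy of the semiclassical trace formula*, J. Phys. A 31 (1998).

[Se] A. Selberg, *Harmonic analysis and discontinuous groups in weakly symmetric Riemannian spaces with applications to Dirichlet series*, J. Indian Math. Soc. 20 (1956).

[Ta] M. Taylor, *Pseudodifferential Operators*, Princeton University Press, 1981.

[Vo] A. Voros, *Unstable periodic orbits and semiclassical quantisation*, J. Phys. A 21 (1988).
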